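\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Ott--Sudan limit]{Ott--Sudan limit of the two-species Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study long ion-acoustic waves of amplitude $\e$ in a plasma with kinetic, weakly collisional electrons and mass ratio of order $\e^2$. We prove that on every finite interval of the slow time they converge to solutions of the Korteweg--de Vries equation with Landau damping proposed by Ott and Sudan. The ions may be cold or warm. For Boltzmann electrons, the proof gives the KdV limit of the collisionless Vlasov--Poisson system at a fixed positive ion temperature.
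\end{abstract}

\maketitle

\section{Introduction}

A one-dimensional plasma with collisionless ions and weakly collisional electrons is described by
\begin{equation}\label{phys}
\begin{split}
&\p_tg+\xi\p_xg+\mathsf E\p_\xi g=0,\\
&\theta\p_tf+v\p_xf-\mathsf E\p_vf=\nu\p_v(\p_vf+vf),\\
&\p_x\mathsf E=n_i-n_e,\qquad n_i=\int g\,d\xi,\quad n_e=\int f\,dv.
\end{split}
\end{equation}
Here $g(t,x,\xi)$ and $f(t,x,v)$ are the distributions of the ions and the electrons, and $\mathsf E$ is the electric field. The position $x\in\R$ is measured in Debye lengths, and the velocities $\xi,v\in\R$ in units of $\sqrt{T_e/m_i}$ and $\sqrt{T_e/m_e}$. The parameters are $\theta=\sqrt{m_e/m_i}$ and the collision frequency $\nu$.

In 1969 Ott and Sudan \cite{OS} argued that, when the amplitude of a long ion-acoustic wave is comparable to $\theta$, resonant electrons add a nonlocal damping term to the KdV equation. Their equation is widely used, but to our knowledge it has only been derived formally. The rigorous KdV limits for plasmas \cite{GP,LLS,HK,DYY,DLYY} prescribe a Boltzmann law for the electrons, which removes this term from the start. We derive the Ott--Sudan equation from \eqref{phys}.

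\subsection{Formal Ott--Sudan expansion}
We make the Gardner--Morikawa change of variables $\e^{1/2}(x-Vt)\to x$, $\e^{3/2}t\to t$, and put
\[
\mathsf E=\e^{3/2}E,\qquad \nu=\e^{1/2}\kappa,\qquad D=\e\p_t-V\p_x .
\]
Thus $\kappa$ is the ratio of the wavelength to the mean free path. The system becomes
\begin{subequations}\label{sys}
\begin{align}
&Dg+\xi\p_xg+\e E\p_\xi g=0,\label{ion}\\
&\theta Df+v\p_xf-\e E\p_vf=\kappa\p_vq,\qquad q:=\p_vf+vf,\label{ele}\\
&\e\p_xE=N-\rho,\qquad n_i=1+\e N,\quad n_e=1+\e\rho.\label{poi}
\end{align}
\end{subequations}
The electron equilibrium is $\mu(v)=\mu_0e^{-v^2/2}$, with $\mu_0=(2\pi)^{-1/2}$. For the ion equilibrium $G$ we consider two cases.

\emph{The case $T_i=0$.} $G$ is the Dirac mass at $0$, and $\xi_*=0$. This is the setting of \cite{OS}.

\emph{The case $T_i>0$.} $G\in C^2(\R)$ is even, nonincreasing on $[0,\infty)$, has integral $1$ and has support $[-\xi_*,\xi_*]$. It does not depend on $\e$.

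For $V>\xi_*$ let $m_k=\int(V-\xi)^{-k}G\,d\xi$. Suppose that $E=-\p_xU+O(\e)$.

\medskip
\emph{The coefficients of $\e$.} We find $f\approx(1+\e U)\mu$ and $g\approx G+\e UG'/(\xi-V)$. Hence $\rho\approx U$ and $N\approx m_2U$, and \eqref{poi} requires
\begin{equation}\label{speed}
m_2=1,\qquad V>\xi_*.
\end{equation}
We assume that such a $V$ exists. By Jensen's inequality it does whenever $\xi_*\le1$. When $T_i=0$, $V=m_k=1$.

\medskip
\emph{The coefficients of $\e^2$.} The departure from the Boltzmann law is measured by
\begin{equation}\label{Omega}
\Omega=\e^{-1}(n_eE+\p_x\rho).
\end{equation}
Let $\theta/\e\to\alpha$. Linearizing \eqref{ele} and using Landau's rule at the resonance $v=\theta V$ gives $\Omega\approx-\beta|\p_x|U$, where $\beta=\alpha V\sqrt{\pi/2}$. Multiplying \eqref{ion} by $(V-\xi)^{-1}$ and integrating then leads to
\begin{equation}\label{OS}
2m_3\p_tU+(3m_4-1)U\p_xU+\p_x^3U+\beta|\p_x|U=0 .
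\end{equation}
When $T_i=0$ this is the equation of Ott and Sudan,
\[
\p_tU+U\p_xU+\tfrac12\p_x^3U+\alpha\sqrt{\pi/8}\,|\p_x|U=0.
\]
For $U_0\in H^8(\R)$ and $\beta\ge0$, equation \eqref{OS} has a global solution in $C([0,\infty);H^8)$; see \cite{KPV,MR}.

The linearization of \eqref{ele} is the doubtful step. The wave traps electrons with $|v|\lesssim\e^{1/2}$, and without collisions this is predicted to stop the damping \cite{MM}. Collisions spread the resonance over a layer of width $\kappa^{1/3}$ \cite{SO,Cal}. One expects the linear rate when this layer is wider than the trapping region \cite{ZK}, that is, when $\e^{3/2}\ll\kappa\ll1$.

\subsection{Main result}
Put $j=\e^{-1}\int\xi g\,d\xi$ and $j_e=\int vf\,dv$. For a function $W(t,x)$ we define the relative entropy of the electrons by
\[
s_W=\e^{-2}\int\Big(f\log\frac f{e^{\e W}\mu}-f+e^{\e W}\mu\Big)dv .
\]
When $T_i=0$, the relative energy of the ions is
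\[
e_W=\tfrac12(S-2jW+n_iW^2),\qquad S=\e^{-2}\int\xi^2g\,d\xi .
\]
When $T_i>0$, fix $\xi_1\in(\xi_*,V)$ and $A\in C_c^\infty(\R)$ with $A=(V-\xi)^{-1}$ on $[-\xi_1,\xi_1]$. Write $\{G>\lambda\}=(-a_\lambda,a_\lambda)$, with $a_\lambda=0$ if this set is empty, and let
\begin{equation}\label{Hdef}
\begin{gathered}
H(g,\xi)=\frac12\int_0^\infty\big(\mathbf 1_{\lambda<g}-\mathbf 1_{\lambda<G(\xi)}\big)(\xi^2-a_\lambda^2)\,d\lambda,\\
h_W=\e^{-2}H\big(g,\xi-\e WA(\xi)\big),\qquad e_W=\int h_W\,d\xi .
\end{gathered}
\end{equation}
The integrand in $H$ is nonnegative. We omit the index when $W=0$. The free energy, the modulated energy and the dissipation are
\begin{gather*}
\cE(t)=\int\Big(e+\frac\e2E^2+s\Big)dx,\qquad
\cH(t)=\int\Big(e_U+\frac\e2E^2+s_U\Big)dx,\\
\cD(t)=\frac{\kappa}{\theta\e^3}\int_0^td(t')^2\,dt',\qquad d(t)^2=\iint\frac{q^2}f\,dv\,dx .
\end{gather*}

\begin{definition}\label{def}
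A \emph{solution} is a distributional solution of the initial value problem for \eqref{sys}, with $f,g\ge0$, which satisfies Amp\`ere's law and the energy inequality:
\begin{equation}\label{amp}
\e DE=\frac{j_e}{\e\theta}-j,\qquad \cE(t)+\cD(t)\le\cE(0)\quad\text{for a.e. }t.
\end{equation}
When $T_i>0$, we require $g$ to be bounded uniformly in $\e$. When $T_i=0$, we retain from \eqref{ion} only the moment equations
\begin{equation}\label{cold}
DN+\p_xj=0,\qquad Dj+\e\p_x\Big(S-\frac\e2E^2\Big)=n_eE ,
\end{equation}
where $\left(\begin{smallmatrix}n_i&j\\ j&S\end{smallmatrix}\right)$ may be any nonnegative matrix of measures. This covers both Vlasov ions and a pressureless ion fluid.
\end{definition}

\begin{theorem}\label{main}
Let $T_i\ge0$ and assume \eqref{speed}. Let $\tau>0$ and $\alpha\ge0$, and let $U\in C([0,\tau];H^8)$ solve \eqref{OS}. Consider a family of solutions on $[0,\tau]$ with $\cE(0)$ bounded and $\cH(0)\to0$ as $\e\to0$, in one of the following two situations.

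\emph{1) Kinetic electrons.} The parameters $\theta,\kappa>0$ satisfy
\begin{equation}\label{regime}
\theta/\e\to\alpha,\qquad \kappa\to0,\qquad \e^{9/8}/\kappa\to0 .
\end{equation}

\emph{2) Boltzmann electrons.} Equation \eqref{ele} and Amp\`ere's law are replaced by $f=e^{\e\Phi}\mu$ and $E=-\p_x\Phi$, and $\alpha=\cD=0$.

Then
\begin{equation}\label{concl}
\operatorname*{ess\,sup}_{0\le t\le\tau}\Big(\cH(t)+\Big|\cD(t)-\beta V\int_0^t\big\||\p_x|^{1/2}U\big\|_{L^2}^2\,dt'\Big|\Big)\to0 .
\end{equation}
In particular $\rho\to U$ in $L^\infty(0,\tau;L^2+L^1)$, $N\to U$ in $L^\infty(0,\tau;H^{-1})$, and $E\to-\p_xU$ in distributions.
\end{theorem}

\begin{remark}
Neither $U$ nor $\tau$ is small, and the resonant layer need not be prepared. In case 1) one may take $E=0$ and $f=n_i\mu$ at $t=0$. The ion data may be $g=G(\xi-\e U_0A)$ if $T_i>0$, and $n_i=e^{\e U_0}$, $j=n_iU_0$, $S=n_iU_0^2$ if $T_i=0$. By \eqref{concl}, the entropy production has a limit independent of $\kappa$, although $\kappa\to0$.
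\end{remark}

\begin{remark}
We do not reach the expected threshold $\kappa\gg\e^{3/2}$, and we obtain no rate of convergence. The energy allows potentials of height $\e^{3/4}$, and \eqref{regime} says that even these trap only a negligible part of the layer. The compact support of $G$ excludes resonant ions.
\end{remark}

Our starting point is the idea that Guo and Pu \cite{GP} used for the pressureless Euler--Poisson system. They do not estimate the ion density directly. They exchange it for a potential through $(1-\e\p_x^2)\phi\approx N$, and then control time derivatives of $\phi$ by the continuity equation. In \eqref{sys} the true potential carries fast electron oscillations, and no such control is available. We therefore take their relation as a \emph{definition}:
\begin{equation}\label{phi}
\phi=\Lambda N,\qquad \Lambda=(1-\e\p_x^2)^{-1},\qquad F=E+\p_x\phi .
\end{equation}
Then $\phi$ varies on the ion time scale, and the dissipation controls the remaining field $F$.

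Two difficulties remain. First, to compute $\Omega$ one tests \eqref{ele} with a version of $1/v$ regularized at the scale $\kappa^{1/3}$. The force term then produces an error of size $\e\kappa^{-2/3}\|E\|_{L^2}$, while we only know that $\|E\|_{L^2}\lesssim\e^{-1/2}$. We let the test function depend on $v$ through $\sgn v$ and the energy $v^2/2-\e\phi$. This replaces $E$ by $F$, at the cost of terms in $D\phi$, which \eqref{phi} controls.

Second, for warm ions one meets the quadratic term $E\int A'(g-G)\,d\xi$, which also loses a factor $\e^{-1/2}$. The Poisson equation handles it only if $A'$ is constant. We write $A'=A'(0)+\xi B$ and turn the second part into a derivative by using the transport equation for $H(g,\xi)$.

The KdV limit of the Euler--Poisson system is due to Guo and Pu \cite{GP} and to Lannes, Linares and Saut \cite{LLS}. The closest kinetic result is that of Han-Kwan \cite{HK}, who adapted Brenier's modulated energy \cite{Br} to asymptotically monokinetic ions. Part 2) of Theorem \ref{main} removes this cold-ion restriction. Ions with Landau collisions are treated in \cite{DYY,DLYY}. The massless electron limits \cite{Her,BGNS,FG} justify the Boltzmann law itself, whereas $\Omega$ is its first correction. Casimir functionals like \eqref{Hdef} were used for quasineutral limits in \cite{HH}. Passing to the limit in the dissipation by lower semicontinuity goes back to \cite{BGL}, and Lemma \ref{LF} uses a hypocoercive cross term as in \cite{DMS}.

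Section 2 treats the electrons. Sections 3 and 4 prove the theorem for $T_i>0$ and $T_i=0$. Throughout, $\|\cdot\|$ is the norm of $L^2(\R_x)$ and
\[
\tn a=\|a\|+\e^{1/2}\|a\|_{L^\infty}.
\]
Constants are independent of small $\e$, and bounds and $o(1)$ terms are uniform for a.e.\ $t\in[0,\tau]$. We write $\langle a,W\rangle=\int_0^t\!\int aW\,dx\,dt'$ and $\mathcal W=C^1([0,\tau];H^2)$. The notation $a\wto\bar a$ means that $\langle a-\bar a,W\rangle=o(1)$ for every $W\in\mathcal W$. It is implied by weak convergence in $L^2((0,\tau)\times\R)$. Note that $U$, $\p_tU$, $\p_xU$ and $\p_x^2U$ belong to $\mathcal W$.

\section{Uniform estimates: the electrons}

In this section we use only the following facts about the ions:
\begin{equation}\label{ionfacts}
n_i\ge0,\qquad DN+\p_xj=0,\qquad j^2\lesssim(1+n_i)e .
\end{equation}
For measures, the last inequality is understood for densities with respect to a dominating measure. It is immediate when $T_i=0$ and is proved in Lemma \ref{Lion} when $T_i>0$.

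\subsection{Reduction}
From \eqref{poi}, \eqref{phi} and \eqref{ionfacts} we obtain
\begin{equation}\label{ident}
\begin{gathered}
\phi=\Lambda\rho+\e\p_x\Lambda E,\qquad F=\Lambda(E+\p_x\rho),\qquad \rho=\phi-\e\p_xF,\\
D\phi=-\p_x\Lambda j,\qquad \e D\p_x\phi=(1-\Lambda)j .
\end{gathered}
\end{equation}
The kernel of $\Lambda$ is $(2\sqrt\e)^{-1}e^{-|x|/\sqrt\e}$. Hence
\begin{equation}\label{kernel}
\sqrt\e\,|\p_x\Lambda a|\le\Lambda|a|,\qquad
\|\Lambda a\|+\e^{1/4}\|\Lambda a\|_{L^\infty}\lesssim\min\big(\|a\|,\e^{-1/4}\|a\|_{L^1}\big).
\end{equation}
The inequality $(\sqrt x-\sqrt y)^2\le x\log(x/y)-x+y$ and Young's inequality give, pointwise in $(t,x)$,
\begin{equation}\label{entropy}
\begin{gathered}
\int(\sqrt f-\sqrt\mu)^2dv\le\e^2s,\qquad \int(1+v^2)f\,dv\lesssim1+\e^2s,\\
\e|\rho|\le\int(1+|v|)|f-\mu|\,dv\lesssim\e s^{1/2}+\e^2s .
\end{gathered}
\end{equation}
In particular $\int|a\rho|\,dx\lesssim\tn a$.

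\begin{lemma}\label{Lbasic}
In both cases of Theorem \ref{main},
\begin{gather*}
\|\phi\|+\|\Lambda|j|\|\lesssim1,\qquad \|\phi\|_{L^\infty}\lesssim\e^{-1/4},\qquad \|F\|_{L^\infty}+\|D\phi\|_{L^\infty}\lesssim\e^{-3/4},\\
\tn E+\tn F+\tn{\p_x\phi}+\tn{D\phi}\lesssim\e^{-1/2},\qquad \int|F||j|\lesssim1+\tn F .
\end{gather*}
\end{lemma}

\begin{proof}
The energy gives $\|E\|\lesssim\e^{-1/2}$. Since $\e^2\p_xE\ge-n_e$, \eqref{entropy} shows that $E(x')\ge E(x)-C/\e$ for $x<x'<x+\e$. Averaging in $x'$, or in $x$, gives $\|E\|_{L^\infty}\lesssim\e^{-1}$. The bounds for $\phi$, $F$ and $\p_x\phi=F-E$ now follow from \eqref{ident}--\eqref{entropy}.

Next, $\Lambda n_i=\Lambda n_e+\e^2\p_x\Lambda E\lesssim1$. By \eqref{ionfacts} and the Cauchy--Schwarz inequality, $\Lambda|j|\lesssim(\Lambda e)^{1/2}$. This gives the bounds for $\Lambda|j|$ and $D\phi$. Finally, integration by parts yields
\[
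\int F^2n_i=\int F^2n_e-2\e\int F(\phi-\rho)E\lesssim\tn F^2+\tn F .
\]
The last claim follows from this and \eqref{ionfacts}.
\end{proof}

It is enough to prove \eqref{concl} along a subsequence of any sequence $\e\to0$. We may therefore assume that $\phi$ converges weakly in $L^2((0,\tau)\times\R)$ to some $\bar\phi$. Then also $N\wto\bar\phi$ and $\rho\wto\bar\phi$.

Until the end of the proof of Proposition \ref{Plandau} the electrons are kinetic. Put $\delta=\kappa^{1/3}$ and $\eta=\e/\delta^2$. By \eqref{amp} and \eqref{regime},
\begin{equation}\label{small}
\theta\lesssim\e,\qquad \delta\gg\e^{3/8},\qquad \eta\,\e^{-1/4}\to0,\qquad \|d\|_{L^2(0,\tau)}\lesssim\e^2\delta^{-3/2}.
\end{equation}
Let $f^\perp=f-n_e\mu$. Then $\int f^\perp dv=0$ and $\p_vf^\perp+vf^\perp=q$.

\begin{lemma}\label{Lq}
For functions $a(x)$, $\Xi(v)$ and $\Theta(v)$,
\begin{gather}
\iint|a\,\Xi\,q|\,dv\,dx\lesssim\big(\|\Xi\|_{L^2(\mu\,dv)}+\e^{1/2}\|\Xi\|_{L^\infty}\big)\tn a\,d,\label{q1}\\
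\Big|\int\Theta f^\perp dv\Big|\lesssim\min\big(\|\Theta\|_{L^1},\|\Theta\|_{L^\infty}\big)\int|q|\,dv .\label{q2}
\end{gather}
For $\Xi=(|v|+\delta)^{-m}$ with $m\ge1$, the bracket in \eqref{q1} is $O(\delta^{1/2-m})$.
\end{lemma}

\begin{proof}
We have $f\le2\mu+2(\sqrt f-\sqrt\mu)^2$. So \eqref{q1} follows from the Cauchy--Schwarz inequality and \eqref{entropy}. For \eqref{q2}, let $\bar\Theta=\int\Theta\mu\,dv$ and
\[
\Xi=\mu^{-1}\int_v^\infty(\Theta-\bar\Theta)\mu=-\mu^{-1}\int_{-\infty}^v(\Theta-\bar\Theta)\mu .
\]
Using the first formula for $v\ge0$ and the second for $v\le0$, we bound $\|\Xi\|_{L^\infty}$ by a constant times either norm of $\Theta$. Moreover $\int\Theta f^\perp=\int(v\Xi-\Xi')f=\int\Xi q$.
\end{proof}

\begin{lemma}\label{LF}
We have $\int_0^\tau\tn F^2dt\lesssim\e^{-1/2}$.
\end{lemma}

\begin{proof}
Let $p=\int(v^2-1)f\,dv=\int vq\,dv$, and note that $j_e=\int q\,dv$. By \eqref{kernel} and \eqref{entropy},
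\[
\int|a|(|j_e|+|p|)\,dx\lesssim\tn a\,d,\qquad \tn{\Lambda j_e}\lesssim d .
\]
The first moment of \eqref{ele} is
\[
E+\p_x\rho=-\e\rho E-\e^{-1}(\theta Dj_e+\kappa j_e+\p_xp).
\]
We test it with $\Lambda F$. By \eqref{ident},
\[
\langle F,F\rangle=-\e\langle\rho E,\Lambda F\rangle+\frac1\e\langle p,\p_x\Lambda F\rangle-\frac\kappa\e\langle j_e,\Lambda F\rangle+\frac\theta\e\langle j_e,\Lambda DF\rangle-\theta\Big[\int j_e\Lambda F\Big]_0^t .
\]
The first three terms are bounded by $C\int_0^t(\e^{1/4}+\e^{-3/2}d)\|F\|$. Amp\`ere's law and \eqref{ident} give $\e DF=j_e/(\e\theta)-\Lambda j$, so the fourth is bounded by $C\int_0^t(\e^{-3}d^2+\e^{-1}d)$. The last is $O(\e^{3/2})$ by \eqref{entropy}. Hence $\int_0^\tau\|F\|^2\lesssim1+\e/\kappa\lesssim\e^{-1/8}$ by \eqref{small}. Lemma \ref{Lbasic} gives $\e\|F\|_{L^\infty}^2\lesssim\e^{-1/2}$.
\end{proof}

\subsection{Estimates in the resonant layer}
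Define
\[
\Gamma^\e(t,x,Y)=\frac{\delta^2}{\e^2}\,\frac q{\sqrt f}(t,x,\delta Y),\qquad
\gamma^\e(t,x,Y)=\frac{\delta^2}{\e^2}\,q(t,x,\delta Y).
\]
Then
\begin{equation}\label{DGamma}
\cD(t)=\frac\e\theta\int_0^t\!\iint|\Gamma^\e|^2\,dY\,dx\,dt' .
\end{equation}
Along a further subsequence, $\Gamma^\e$ converges weakly in $L^2$ to some $\Gamma$.

Let $\mathcal Z$ be the set of smooth functions $\zeta:\R\to\mathbb C$ which are constant near $0$ and satisfy
\[
Y\zeta(Y)=1+\Psi'(Y)\quad\text{for some }\Psi\in C_c^\infty(\R).
\]
The even part of such a $\zeta$ has compact support. We write $[\zeta]=\lim_{R\to\infty}\int_{-R}^R\zeta\,dY$.

\begin{proposition}\label{Player}
For every $\zeta\in\mathcal Z$,
\begin{equation}\label{Obar}
\Omega\wto\bar\Omega:=\alpha V\mu_0[\zeta]\,\p_x\bar\phi+\sqrt{\mu_0}\Big(\p_x\int\Psi\Gamma\,dY-\int\zeta'\Gamma\,dY\Big).
\end{equation}
Moreover $\e\phi\,\Omega\wto0$.
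\end{proposition}

\begin{proof}
Suppose that $\zeta$ is constant on $[-Y_0,Y_0]$. For $|r|\le Y_0^2\delta^2/8$ let
\[
Z(v,r)=\delta^{-1}\zeta(y/\delta),\qquad y=\sgn(v)\sqrt{v^2-2r},
\]
with $Z=\delta^{-1}\zeta(0)$ where $v^2\le2r$. This function is constant for $|v|\le Y_0\delta/2$, and $|y|$ is comparable to $|v|$ wherever it is not locally constant. Therefore it is smooth, and
\begin{equation}\label{Z}
|\p_r^a\p_v^bZ|\lesssim(|v|+\delta)^{-1-2a-b},\qquad v\p_rZ+\p_vZ=0 .
\end{equation}
The odd part of $Z$ is supported where $y$ is real and $|y|\ge Y_0\delta$. There $v\,dv=y\,dy$ and $\mu(v)=e^{-r}\mu(y)$. Hence
\begin{equation}\label{gauss}
\int\p_vZ\,\mu\,dv=\int vZ\mu\,dv=\ell e^{-r},\qquad \ell=\int\big(1+\Psi'(y/\delta)\big)\mu(y)\,dy\to1 .
\end{equation}

From now on $Z$ is evaluated at $r=\e\phi$. This is allowed because $\e|\phi|/\delta^2\lesssim\eta\e^{-1/4}\to0$. By \eqref{Z} we have the cancellation
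\begin{equation}\label{cancel}
(v\p_x-\e E\p_v)Z=-\e F\p_vZ .
\end{equation}
Let $W\in\mathcal W$, let $\chi(r)$ be either $1$ or $r$, and put
\[
\psi=W\chi(\e\phi),\qquad w=e^{\e\phi}\psi .
\]
We have to show that $\langle\Omega,\psi\rangle=\chi(0)\langle\bar\Omega,W\rangle+o(1)$. The error bounds below depend on $W$ only through its norm, so in deriving them we may assume that $W$ has compact support. By Lemma \ref{Lbasic},
\begin{equation}\label{w}
\|w-\chi(0)W\|_{H^1\cap W^{1,\infty}}=o(1),\qquad \tn{Dw}\lesssim1 .
\end{equation}

We test \eqref{ele} with the Lipschitz function $\e^{-2}wZ$. Using $D\mu=0$ and \eqref{cancel}, we get
\begin{equation}\label{weak}
\frac\theta\e\Big[\iint(f-\mu)wZ\Big]_0^t=I+II+III+IV+V_0,
\end{equation}
where, with integration over $(0,t)\times\R_x\times\R_v$,
\begin{gather*}
I=\frac\theta{\e^2}\iiint(f-\mu)D(wZ),\qquad
II=\frac1{\e^2}\iiint n_e\mu\,(vZ\p_xw-\e Fw\p_vZ),\\
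III=\frac1{\e^2}\iiint f^\perp vZ\p_xw,\qquad
IV=-\frac1\e\iiint f^\perp Fw\p_vZ,\qquad
V_0=-\frac{\delta^3}{\e^2}\iiint qw\p_vZ .
\end{gather*}
The left side of \eqref{weak} is $O(\e/\delta)$ by \eqref{entropy}.

\medskip
\emph{Estimate of $I$.} Write $f-\mu=f^\perp+\e\rho\mu$. We have $D(wZ)=ZDw+\e wD\phi\,\p_rZ$, with $\|Z\|_{L^\infty_v}\lesssim\delta^{-1}$ and $\|\p_rZ\|_{L^1_v}\lesssim\delta^{-2}$. By Lemma \ref{Lq} and \eqref{small}, the contribution of $f^\perp$ is bounded by
\[
C\e^{-1}(\delta^{-1}+\e^{1/2}\delta^{-2})\|d\|_{L^2}\lesssim\e\delta^{-5/2}+\e^{3/2}\delta^{-7/2}\lesssim\e^{1/16}.
\]
The rest of $I$ is $(\theta/\e)\langle\rho,D(WM(\e\phi))\rangle$, where $M(r)=e^r\chi(r)\int Z(v,r)\mu\,dv$. Here
\[
M(0)\to\chi(0)\mu_0[\zeta],\qquad |M|\lesssim1,\qquad|M'|\lesssim\delta^{-2},\qquad|M''|\lesssim\delta^{-4}.
\]
We insert $\rho=\phi-\e\p_xF$. The function $P(\phi)=\int_0^\phi\e zM'(\e z)\,dz$ is $O(\eta\phi^2)$, and $\phi\,DM(\e\phi)=DP(\phi)$. After an integration by parts,
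\[
\langle\phi,D(WM(\e\phi))\rangle=M(0)\langle\phi,DW\rangle+O(\eta).
\]
The remaining term is $\theta\langle F,\p_xD(WM)\rangle$. By \eqref{ident},
\begin{align*}
\p_xD(WM)={}&MD\p_xW+\e M'(\p_x\phi\,DW+\p_xW\,D\phi)\\
&+\e^2M''W\p_x\phi\,D\phi+M'W(1-\Lambda)j .
\end{align*}
By Lemmas \ref{Lbasic} and \ref{LF} it is therefore bounded by
\[
C\int_0^\tau\Big(\e(1+\eta\e^{-1/2}+\eta^2\e^{-5/4})\|F\|+\eta(1+\tn F)\Big)dt
\lesssim\e^{3/4}+\eta^2\e^{-1/2}+\eta\e^{-1/4}.
\]
This tends to zero by \eqref{small}. Thus
\[
I=-\chi(0)\alpha V\mu_0[\zeta]\langle\bar\phi,\p_xW\rangle+o(1).
\]

\medskip
\emph{Estimate of $II$.} This term can be computed exactly. By \eqref{gauss},
\[
II=\frac\ell{\e^2}\langle n_ee^{-\e\phi},\p_xw-\e Fw\rangle=\frac\ell{\e^2}\langle n_e,\p_x\psi-\e E\psi\rangle=-\ell\langle\Omega,\psi\rangle .
\]

\medskip
\emph{Estimate of $III$.} By \eqref{Z}, $vZ=1+\Psi'(v/\delta)+\Theta$ with $\|\Theta\|_{L^1_v}\lesssim\e|\phi|/\delta$. The constant does not contribute. By Lemma \ref{Lq}, $\Theta$ contributes $O(\e\delta^{-5/2})$. Moreover
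\[
\int\Psi'(v/\delta)f^\perp dv=-\delta\int\Psi(v/\delta)q\,dv+\delta\int v\Psi(v/\delta)f^\perp dv .
\]
Since $\|\delta v\Psi(v/\delta)\|_{L^1}\lesssim\delta^3$, the last term contributes $O(\delta^{3/2})$. Hence
\[
III=-\Big\langle\int\Psi\gamma^\e dY,\p_xw\Big\rangle+o(1).
\]

\medskip
\emph{Estimate of $IV$.} We have $\int f^\perp\p_vZ=-\int Zq+\int vZf^\perp$, and $vZ$ is bounded. Lemmas \ref{Lq} and \ref{LF} give
\[
|IV|\lesssim\e^{-1}\delta^{-1/2}\int_0^\tau\tn F\,d\,dt\lesssim\eta\e^{-1/4}\to0 .
\]

\medskip
\emph{Estimate of $V_0$.} By \eqref{Z}, $\p_vZ=\delta^{-2}\zeta'(v/\delta)+O(\e|\phi|(|v|+\delta)^{-4})$. So \eqref{q1} gives
\[
V_0=-\Big\langle\int\zeta'\gamma^\e dY,w\Big\rangle+O(\eta).
\]

Finally, $\gamma^\e=\Gamma^\e\sqrt{f(\delta Y)}$, and $\|\sqrt{f(\delta Y)}-\sqrt{\mu(\delta Y)}\|_{L^2_{x,Y}}\lesssim\e\delta^{-1/2}$ by \eqref{entropy}. With \eqref{w}, this shows that
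\[
\sqrt{f(\delta Y)}\,(\Psi\p_xw+\zeta'w)\to\chi(0)\sqrt{\mu_0}\,(\Psi\p_xW+\zeta'W)\quad\text{in }L^2_{t,x,Y}.
\]
We can thus pass to the limit in $III+V_0$, and \eqref{weak} gives both claims.
\end{proof}

\subsection{Control of $\Omega$ and of the dissipation}
The limit $\bar\Omega$ cannot depend on $\zeta$. This fact determines it, and also bounds the dissipation from below with the exact constant.

\begin{proposition}\label{Plandau}
We have $\Omega\wto-\beta|\p_x|\bar\phi$. If $\alpha>0$, then $\bar\phi\in L^2(0,\tau;H^{1/2})$ and
\begin{equation}\label{lower}
\cD(t)\ge\beta V\int_0^t\big\||\p_x|^{1/2}\bar\phi\big\|^2dt'-o(1).
\end{equation}
\end{proposition}

\begin{proof}
The Fourier transform of \eqref{Obar} in $x$ is
\begin{equation}\label{fourier}
\widehat{\bar\Omega}=ik\alpha V\mu_0[\zeta]\,\widehat{\bar\phi}+\sqrt{\mu_0}\int(ik\Psi-\zeta')\widehat\Gamma\,dY .
\end{equation}
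The right side is continuous in the triple $([\zeta],\Psi,\zeta')\in\mathbb C\times L^2\times L^2$, and this space is separable. So, outside one null set of $(t,k)$, \eqref{fourier} holds for all limits of triples coming from $\mathcal Z$.

For $k\ne0$ let
\begin{equation}\label{airy}
\zeta_k(Y)=ik\int_0^\infty e^{-ikY\sigma-k^2\sigma^3/3}\,d\sigma,\qquad\Psi_k=\frac{\zeta_k'}{ik}.
\end{equation}
Then $\zeta_k''=ik(Y\zeta_k-1)$, that is, $Y\zeta_k=1+\Psi_k'$. Dirichlet's integral and Plancherel's theorem give
\[
[\zeta_k]=i\pi\sgn k,\qquad
\|\zeta_k'\|_{L^2}^2=2\pi|k|^3\int_0^\infty\sigma^2e^{-2k^2\sigma^3/3}d\sigma=\pi|k| .
\]
By Lemma \ref{Lapp} in the Appendix, we may use $\zeta_k$ and $\zeta_{-k}$ in \eqref{fourier}. Recall that $\beta=\pi\mu_0\alpha V$. With $\zeta_k$ the integral vanishes, and we find $\widehat{\bar\Omega}=-\beta|k|\widehat{\bar\phi}$. With $\zeta_{-k}$ we find
\[
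\widehat{\bar\Omega}=\beta|k|\widehat{\bar\phi}-2\sqrt{\mu_0}\int\zeta_{-k}'\widehat\Gamma\,dY .
\]
Hence $\beta|k|\widehat{\bar\phi}=\sqrt{\mu_0}\int\zeta_{-k}'\widehat\Gamma\,dY$. By the Cauchy--Schwarz inequality,
\[
\int|\widehat\Gamma|^2dY\ge\alpha\beta V|k|\,|\widehat{\bar\phi}|^2 .
\]
Now \eqref{DGamma} and weak lower semicontinuity give \eqref{lower} for each $t$. The error is uniform in $t$, because $\cD$ is monotone and the lower bound is continuous.
\end{proof}

For Boltzmann electrons $\Omega=0$. Thus $\Omega\wto-\beta|\p_x|\bar\phi$ and $\e\phi\Omega\wto0$ hold in both cases of Theorem \ref{main}, and from now on we treat the two cases together.

\begin{corollary}\label{Cor}
We have $E\wto-\p_x\bar\phi$ and
\[
\big|\langle\rho E,U\rangle-\langle\bar\phi,U\p_xU\rangle\big|\lesssim\int_0^t\cH\,dt'+o(1).
\]
\end{corollary}

\begin{proof}
The first claim follows from $E+\p_x\rho=\e\Omega-\e\rho E$ and $\|\rho E\|_{L^1}\lesssim\e^{-1/2}$. Next, \eqref{Omega} and \eqref{ident} give
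\[
\rho E=\e\phi\Omega-\e\phi\rho E-\p_x\Sigma,\qquad \Sigma=\rho\phi-\tfrac12\phi^2+\tfrac\e2F^2 .
\]
Since $\|\e\phi\rho E\|_{L^1}\lesssim\e^{1/4}$, we obtain $\langle\rho E,U\rangle=\langle\Sigma,\p_xU\rangle+o(1)$. Write
\[
\Sigma=\rho U-\tfrac12U^2+\Big\{(\rho-U)(\phi-U)-\tfrac12(\phi-U)^2+\tfrac\e2F^2\Big\}.
\]
By definition,
\begin{equation}\label{sU}
s_U=s-\rho U+\e^{-2}(e^{\e U}-1-\e U),
\end{equation}
so $\int s_U\lesssim1$. As in \eqref{entropy},
\begin{equation}\label{rhoU}
|\rho-U|\lesssim s_U^{1/2}+\e s_U+\e U^2 .
\end{equation}
Then \eqref{ident} and \eqref{kernel} give $\|\phi-U\|^2+\e\|F\|^2\lesssim\cH+\e$. The braces are therefore bounded in $L^1$ by $C\cH+o(1)$. We conclude by using $\rho\wto\bar\phi$ and $\int U^2\p_xU=0$.
\end{proof}

\section{Modulated energy estimates: the case $T_i>0$}

Put $g_1=(g-G)/\e$ and
\[
c(\xi)=1-(V-\xi)A(\xi),\qquad B(\xi)=\frac{A'(\xi)-V^{-2}}\xi .
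\]
The function $c$ is bounded and vanishes on $[-\xi_1,\xi_1]$. Since $A'(0)=V^{-2}$, the functions $B$, $B'$ and $\xi B$ are smooth and bounded. Integration by parts and \eqref{speed} give
\begin{equation}\label{moments}
\int A'G=1,\quad-\int\xi A^2G'=2Vm_3-1,\quad-\int A(A^2-V^{-2})G'=3m_4-V^{-2}.
\end{equation}

\subsection{Reduction}

\begin{lemma}\label{Lion}
For each fixed $L$ we have, pointwise in $(t,x)$,
\begin{equation}\label{ionbounds}
\begin{gathered}
\int|g-G|\,d\xi\lesssim(\e^2e)^{1/3},\qquad\int_{|\xi|\le L}|\xi g_1|\,d\xi\lesssim e^{1/2},\\
\int_{|\xi|>\xi_1}\xi^2g\,d\xi\lesssim\e^2\min(e,e_U).
\end{gathered}
\end{equation}
Moreover \eqref{ionfacts} holds, and $\|E\|_{L^\infty}\lesssim\e^{-7/8}$.
\end{lemma}

\begin{proof}
Let $X_\lambda$ be the symmetric difference of $\{g>\lambda\}$ and $\{G>\lambda\}$. It is empty for $\lambda\ge C$, and
\[
|g-G|=\int_0^\infty\mathbf 1_{X_\lambda}d\lambda,\qquad
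2\e^2e=\int_0^\infty\!\int_{X_\lambda}|\xi^2-a_\lambda^2|\,d\xi\,d\lambda .
\]
Since $|\xi^2-a_\lambda^2|\ge(|\xi|-a_\lambda)^2$, the inner integral controls $|X_\lambda|^3$. By the substitution $z=\xi^2-a_\lambda^2$ on each half-line, it also controls $(\int_{X_\lambda\cap[-L,L]}|\xi|\,d\xi)^2$. H\"older's inequality in $\lambda$ gives the first two bounds. The third follows from $H(g,\xi)\ge g(\xi^2-\xi_*^2)/2$ for $|\xi|\ge\xi_*$. The second and third imply \eqref{ionfacts}.

On an interval of length $\e^{3/4}$, the mean of $|E|$ is $O(\e^{-7/8})$. The oscillation of $E$ there is at most $\e^{-2}\int|n_i-n_e|\lesssim\e^{-5/6}$, by \eqref{entropy} and \eqref{ionbounds}.
\end{proof}

\begin{lemma}\label{Lquad}
Let $b(\xi)$ be smooth and bounded. Then
\begin{gather}
\int bh\,d\xi=\int bh_U\,d\xi+U\int b\,\xi Ag_1\,d\xi+\frac{U^2}2\int b\,\xi A^2G'\,d\xi+o(1)\quad\text{in }L^1_x,\label{expand}\\
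\int b\,\xi Ag_1\,d\xi\wto-\bar\phi\int b\,\xi A^2G'\,d\xi .\label{response}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{Hdef}, the derivative of $H$ in its second argument is $\xi(g-G(\xi))$. Integrating from $\xi$ to $\xi-\e UA$ gives
\[
h_U=h-U\xi Ag_1-\tfrac12U^2\xi A^2G'+\tfrac12U^2A^2(g-G)+O(\e|UA|^3).
\]
Together with \eqref{ionbounds}, this proves \eqref{expand}.

For $\omega\in C_c^\infty(\R_\xi)$, equation \eqref{ion} gives
\begin{equation}\label{mom}
\e\p_t\int\omega g_1+\p_x\int(\xi-V)\omega g_1=E\int\omega'G+E\int\omega'(g-G).
\end{equation}
By \eqref{ionbounds}, the first term tends to zero in distributions, and the last is $O(\e^{1/6})$ in $L^{6/5}_x$. Take $\omega=b\,\xi A^2$, so that $(\xi-V)\omega=(c-1)b\,\xi A$. The moment containing $c$ is $O(\e)$ in $L^1_x$. By Corollary \ref{Cor}, the $x$-derivative of \eqref{response} holds in distributions. The left side of \eqref{response} is bounded in $L^\infty(0,\tau;L^2)$ by \eqref{ionbounds}, so this identifies its weak limit.
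\end{proof}

\begin{proposition}\label{Pion}
There are $R$ and $\Pi=\Pi_1+\Pi_2$ such that
\begin{gather}
\p_tR+\p_x\Pi=\Omega+\p_x^2E+(V^{-2}-1)\rho E+o(1),\label{P1}\\
\cH=\cE-V\int RU\,dx+Vm_3\|U\|^2+o(1),\label{P2}\\
R\wto2m_3\bar\phi,\quad\Pi_1\wto(3m_4-V^{-2})\big(U\bar\phi-\tfrac12U^2\big),\quad\|\Pi_2\|_{L^1}\lesssim\cH+o(1).\label{P3}
\end{gather}
The error in \eqref{P1} is measured in $L^1_x$, and \eqref{P2} also holds at $t=0$.
\end{proposition}

\begin{proof}
Take $\omega=A$ in \eqref{mom}, divide by $\e$, and use $A'=V^{-2}+\xi B$. We get
\begin{equation}\label{momA}
\p_t\int Ag_1+\e^{-2}\p_x\int cg=\frac{E+\p_xN}\e+V^{-2}EN+E\int\xi Bg_1 .
\end{equation}
The Poisson equation removes $N$:
\[
\e^{-1}(E+\p_xN)=\Omega-\rho E+\p_x^2E,\qquad EN=\rho E+\tfrac\e2\p_x(E^2).
\]
To treat the last term of \eqref{momA}, we write
\[
H(g,\xi)=\frac{\xi^2}2g-\frac12\int_0^ga_\lambda^2\,d\lambda+\int_{|\xi|}^\infty zG(z)\,dz .
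\]
The middle term is a Lipschitz function of $g$. Since $g$ is bounded and $E\in L^\infty_tW^{1,1}_{\rm loc}$, this term also solves \eqref{ion}, by the renormalization theorem of DiPerna and Lions \cite{DL}. Hence
\[
(D+\xi\p_x+\e E\p_\xi)h=E\xi g_1 .
\]
Multiplying by $B$ and integrating in $\xi$, we obtain
\[
E\int\xi Bg_1=\e\p_t\int Bh+\p_x\int(\xi-V)Bh-\e E\int B'h .
\]
The last term is $O(\e^{1/8})$ in $L^1_x$ by Lemma \ref{Lion}. This proves \eqref{P1} with
\[
R=\int Ag_1-\e\int Bh,\qquad
\Pi=\int(V-\xi)Bh+\e^{-2}\int cg-\frac{\e E^2}{2V^2}.
\]

Since $VA=\xi A+1-c$, we have
\[
VR=\int\xi Ag_1\,d\xi+\rho+\e\p_xE+O(\e),
\]
with the error in $L^1_x$. Then \eqref{P2} follows from \eqref{sU}, from \eqref{expand} with $b=1$, and from \eqref{moments}. In the same way, \eqref{response} gives $R\wto2m_3\bar\phi$.

Finally, apply Lemma \ref{Lquad} with $b=(V-\xi)B$. On the support of $G$ we have $b\,\xi A=A^2-V^{-2}$. Let $\Pi_1$ be the sum of the second and third terms on the right side of \eqref{expand}. Its limit is given by \eqref{response} and \eqref{moments}. By \eqref{ionbounds}, the rest of $\Pi$ is bounded in $L^1_x$ by $C\cH+o(1)$.
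\end{proof}

\subsection{Energy estimates}

\begin{proof}[\textbf{Proof of Theorem \ref{main} for $T_i>0$}]
We test \eqref{P1} with $U$. By \eqref{P3}, Proposition \ref{Plandau} and Corollary \ref{Cor},
\begin{align*}
\Big[\int RU\Big]_0^t={}&\big\langle\bar\phi,\ 2m_3\p_tU+(3m_4-1)U\p_xU+\p_x^3U-\beta|\p_x|U\big\rangle\\
&+O\Big(\int_0^t\cH\Big)+o(1).
\end{align*}
By \eqref{OS}, the first term on the right equals $-2\beta\langle\bar\phi,|\p_x|U\rangle$. Also by \eqref{OS}, $m_3[\|U\|^2]_0^t=-\beta\langle U,|\p_x|U\rangle$. We insert these identities in \eqref{P2} and use the energy inequality and $\cH(0)\to0$. This gives
\begin{equation}\label{gron}
\cH(t)+\cD(t)\le\beta V\big\langle2\bar\phi-U,|\p_x|U\big\rangle+C\int_0^t\cH\,dt'+o(1).
\end{equation}
If $\alpha>0$, \eqref{lower} allows us to complete the square:
\[
\cH(t)+\beta V\int_0^t\big\||\p_x|^{1/2}(\bar\phi-U)\big\|^2dt'\le C\int_0^t\cH\,dt'+o(1).
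\]
If $\alpha=0$, then $\beta=0$ and we simply drop $\cD$. In either case Gronwall's lemma gives $\cH=o(1)$.

By \eqref{rhoU}, $\rho\to U$ in $L^\infty(0,\tau;L^2+L^1)$, so $\bar\phi=U$. Now \eqref{gron} and \eqref{lower} give the limit of $\cD$. The claims for $N$ and $E$ follow from \eqref{poi} and Corollary \ref{Cor}.
\end{proof}

\section{Modulated energy estimates: the case $T_i=0$}

The last proof used the ions only through \eqref{ionfacts} and Proposition \ref{Pion}. It remains to establish that proposition when $V=m_3=m_4=1$. The $L^1$ norm of a measure now means its total variation.

\begin{proof}[\textbf{Proof of Theorem \ref{main} for $T_i=0$}]
We add the two equations in \eqref{cold} and use $n_eE=\e\Omega-\p_x\rho$. The singular terms combine into $\p_x(N-\rho)=\e\p_x^2E$. After division by $\e$,
\[
\p_t(N+j)+\p_x\Big(S-\frac\e2E^2\Big)=\Omega+\p_x^2E .
\]
This is \eqref{P1} with
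\[
R=N+j,\qquad\Pi_1=2jU-n_iU^2,\qquad\Pi_2=2e_U-\tfrac\e2E^2 .
\]
Clearly $\|\Pi_2\|_{L^1}\le2\cH$.

By Lemma \ref{Lbasic}, $\Lambda j$ is bounded in $L^\infty(0,\tau;L^2)$. The equation $D\phi+\p_x\Lambda j=0$ shows that its weak limit is $\bar\phi$. Hence $j=(1-\e\p_x^2)\Lambda j\wto\bar\phi$. Since also $N\wto\bar\phi$, we obtain \eqref{P3}.

Finally, \eqref{poi} gives $\int(N-\rho)U=o(1)$ and $\int n_iU^2=\|U\|^2+o(1)$. With \eqref{sU} and the definition of $e_U$, this proves \eqref{P2}. The argument of Section 3.2 now applies without change.
\end{proof}

\appendix
\section{}

We first prove the approximation lemma used in Proposition \ref{Plandau}.

\begin{lemma}\label{Lapp}
For $k\neq0$, the triple $([\zeta_k],\Psi_k,\zeta_k')$ is a limit in $\mathbb C\times L^2\times L^2$ of triples $([\zeta],\Psi,\zeta')$ with $\zeta\in\mathcal Z$.
\end{lemma}

\begin{proof}
Integration by parts in \eqref{airy} gives $\Psi_k^{(m)}(Y)=O(|Y|^{-2-m})$ at infinity. Let $\vartheta\in C_c^\infty$ equal $1$ near $0$. Put $\Psi=\vartheta(Y/L)\Psi_k$ and define $\zeta$ by $Y\zeta=1+\Psi'$. Then $\zeta=\zeta_k$ near $0$, and the triple of $\zeta$ converges to that of $\zeta_k$ as $L\to\infty$.

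For fixed $L$, subtract $\vartheta(Y/r)(\zeta(Y)-\zeta(0))$ from $\zeta$. The result is constant near $0$. This changes $\zeta'$ by $O(r^{1/2})$ in $L^2$, and changes $\zeta$ and $Y\zeta$ by $O(r^2)$ and $O(r^3)$ in $L^1$. We restore the condition $\int(Y\zeta-1)\,dY=0$ by adding an $O(r^3)$ multiple of a fixed nonnegative bump supported in $(1,2)$. The new function lies in $\mathcal Z$, and $\Psi$ has changed by $O(r^3)$ on a fixed compact set. It remains to let $r\to0$.
\end{proof}

\noindent\emph{On the existence of solutions.} Theorem \ref{main} applies to every solution in the sense of Definition \ref{def}, and its proof does not depend on how the solution is obtained. We only recall the standard construction, for fixed parameters. On a circle, the field is bounded by the mass and the energy, and smooth data give global classical solutions; compare \cite{Deg}. These satisfy \eqref{amp} with equality. One lets the length of the circle tend to infinity and, when $T_i=0$, the initial ion temperature tend to zero. The energy makes $f$ locally equi-integrable. By \eqref{poi} and \eqref{amp}, $E$ is locally bounded in $L^\infty\cap BV$ in $(t,x)$, so it converges strongly. The products $Ef$ and $n_eE$, and $Eg$ when $T_i>0$, then pass to the limit. The energy inequality follows by convexity. For Boltzmann electrons see \cite{Bou}.

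\end{document}
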